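# Streaming Text-to-Pattern Distances in Near-Optimal Space via Difference Covers of Approximate Periods

Claude

*Autonomous unpublished manuscript*

## Abstract

A pattern of length $m$ is preprocessed and discarded. A text then arrives one letter at a time, and after each letter we must report a $(1\pm\varepsilon)$-approximation of the Hamming distance between the pattern and the last $m$ letters. All previous algorithms use space polynomial in $m$. For constant $\varepsilon$, the best bound is $\tilde O(m^{2/5})$.

We give an algorithm with $\tilde O(\varepsilon^{-2})$ space and $\tilde O(\varepsilon^{-2})$ worst-case time per letter. The space is optimal up to polylogarithmic factors. The same bounds hold for every $\ell_p$ distance with $0<p\le2$. We also obtain sketches of size $\tilde O(\varepsilon^{-2})$ for Hamming distance under all cyclic shifts, removing the square-root factor from previous sketches.

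## 1. Introduction

### 1.1 The problem

Let $P$ be a pattern of length $m\ge2$ and $T$ a text of length $n\ge m$, both over $\Sigma=\{0,\dots,\sigma-1\}$ with $\sigma\le n^{O(1)}$. For strings of equal length, let $\mathrm{dist}_0$ be the Hamming distance, and let $\mathrm{dist}_p(X,Y)=\sum_t|X[t]-Y[t]|^p$ for $p>0$.

We use the model of [CGKKP, Uzn]. The pattern is preprocessed offline and is then unavailable, so everything retained about it counts as space. The text is fixed independently of the algorithm's random choices and is read once. The answer for $T[i..i+m)$ is due as soon as its last letter arrives.

Words have $O(\log n)$ bits, and $\tilde O$ hides factors polylogarithmic in $n$. "With high probability" (w.h.p.) means with probability at least $1-n^{-c}$ for any chosen constant $c$.

### 1.2 Previous results

The following bounds are known for Hamming distance.

| Source | Space | Time per letter |
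|---|---|---|
| Clifford, Starikovskaya 2016 [CS] | $\tilde O(\varepsilon^{-5}\sqrt m)$ | $\tilde O(\varepsilon^{-4})$ |
| Starikovskaya, Svagerka, Uznański 2020 [SSU] | $\tilde O(\varepsilon^{-2}\sqrt m)$ | $\tilde O(\varepsilon^{-2})$ |
| Chan, Golan, Kociumaka, Kopelowitz, Porat 2020 [CGKKP] | $\tilde O(\varepsilon^{-3/2}\sqrt m)$ | $\tilde O(\varepsilon^{-3})$ |
| Uznański, November 2026 [Uzn] | $\min\{\varepsilon^{-8/5}m^{2/5},\ \varepsilon^{-1}m^{1/2}\}\,m^{o(1)}$ | $\varepsilon^{-2}m^{o(1)}$ |
| **This paper** | $\tilde O(\varepsilon^{-2})$ | $\tilde O(\varepsilon^{-2})$ |

The bounds of [Uzn] also hold for $p=1$. For other $p$, the best space bounds are $\tilde O(\varepsilon^{-2}\sqrt m)$ when $0<p<1$ and $\tilde O(\varepsilon^{-2-p/2}\sqrt m)$ when $1<p\le2$ [SSU].

For all $0\le p\le2$, $\Omega(\min\{\varepsilon^{-2},m\})$ bits are necessary [SSU]. This lower bound comes from one-way communication, so it allows arbitrary preprocessing. It has been open since [CS] whether polynomial dependence on $m$ is necessary for fixed $\varepsilon$.

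A related problem is *circular sketching*. Two strings of length $m$ are sketched separately with shared randomness, and a decoder must approximate their Hamming distance under every rotation. Crouch and McGregor [CM] gave sketches of size $\tilde O(\varepsilon^{-2}\sqrt m)$. Golan et al. [GKKPU] improved this to $\tilde O(\min\{\varepsilon^{-2}\sqrt k,\varepsilon^{-3/2}\sqrt m\})$ for distances up to $k$.

### 1.3 New results

**Theorem 1.** Fix $p\in[0,2]$ and let $0<\varepsilon\le1/2$. After preprocessing $P$ in time polynomial in $m$, $\sigma$ and $\log n$, a streaming algorithm reports a $(1\pm\varepsilon)$-approximation of $\mathrm{dist}_p(P,T[i..i+m))$ for every $i$. It uses $\tilde O(\min\{\varepsilon^{-2},m\})$ space and the same worst-case time per letter. W.h.p. all answers are correct.

With the lower bound, this determines the space complexity for every $\varepsilon$, up to polylogarithmic factors.

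**Theorem 2.** Let $\sigma\le m^{O(1)}$. With shared randomness, strings in $\Sigma^m$ can be sketched separately into $\varepsilon^{-2}\,\mathrm{polylog}\,m$ bits so that the following holds. From the sketches of $X$ and $Y$, a decoder obtains w.h.p. a $(1\pm\varepsilon)$-approximation of the Hamming distance between $Y$ and every rotation of $X$.

The powers of the logarithm in Theorem 1 are large, and we do not optimise them. Like [CGKKP, Uzn], and unlike [SSU], we do not preprocess the pattern in one small-space pass.

### 1.4 Approach

We start from the longest-common-extension structures of Bille, Gørtz, Sach and Vildhøj [BGSV]. They store information only on a sparse *difference cover*, from which every shift can be reached. They also reduce text-versus-pattern queries to pattern-versus-pattern queries, by keeping one reference into the pattern per block of text.

A difference cover of $\tau$ shifts needs at least $\sqrt\tau$ elements. We avoid this cost by covering only the approximate periods of the pattern, and by using a cover that consists of the subset sums of $O(\log m)$ approximate periods. We store information only for these generators.

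With such covers, the difference between the pattern and a nearby text window can be written **exactly** as a sum of polylogarithmically many shifted pieces of low-norm vectors. Karp–Rabin fingerprints [KR], evaluated at complex roots of unity, estimate the inner products of these pieces. Since the pieces have low norm, additive estimates give a relative approximation.

We use several other known ideas. Filtering alignments by growing prefixes is due to Porat and Porat [PP], and approximate periods were used for streaming in [CFPSS, CS]. Sampling frequencies by energy appears in [CM, Uzn]. In [Uzn] it is applied to the pattern itself, which is effective for large distances. We apply it to differences between the pattern and its shifts. Lemma 4 is the standard argument on dissociated sets [TV], and Lemma 5 is lattice decoding with preprocessing in the spirit of [LLS].

## 2. Letters as vectors

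If $\varepsilon<m^{-1/2}$, we store the pattern and the current window and compare them directly. So assume $\varepsilon\ge m^{-1/2}$.

**Lemma 3.** There is a map $\varphi:\Sigma\to\mathbb R^\Gamma$, with $\Gamma=(\sigma/\varepsilon)^{O(1)}$, such that for all letters $x,y$:

1. $\mathrm{dist}_p(x,y)\le\|\varphi(x)-\varphi(y)\|^2\le(1+\varepsilon)\,\mathrm{dist}_p(x,y)$;
2. $(\varphi(x)_c-\varphi(y)_c)^2\le(\kappa/\Gamma)\|\varphi(x)-\varphi(y)\|^2$ for every coordinate $c$, where $\kappa=O(\log n)$.

Each coordinate has magnitude $n^{O(1)}$ and can be computed to $O(\log n)$ bits in $\tilde O(1)$ time.

*Proof.* For $p=2$, take $\varphi(x)=x$.

For $p=0$, take $\Gamma=2^{\lceil\log_2\sigma\rceil}$ and $\varphi(x)_c=\sqrt{2/\Gamma}\,(\langle x,c\rangle\bmod2)$, viewing $x$ and $c$ as bit vectors. Distinct letters differ in exactly half the coordinates, so their squared distance is exactly 1.

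For $0<p<2$, we discretise Schoenberg's embedding [Sch]. Put
$$F(u)=e^{-pu}|\exp(\mathrm ie^u)-1|^2\le\min\{4e^{-pu},e^{(2-p)u}\}\le4,\qquad C=\int_{\mathbb R}F.$$
For each $u\in h\mathbb Z\cap[-W,W]$, take as coordinates the real and imaginary parts of $\sqrt{h/C}\,e^{-pu/2}\exp(\mathrm ie^ux)$. If $z=|x-y|\ge1$, these two coordinates contribute $(h/C)z^pF(u+\ln z)$ to the squared distance.

For a suitable $W=O(\log(\sigma/\varepsilon))$, the omitted tails of the integral total at most $\varepsilon C/8$. On the remaining range, $|F'|\le(\sigma/\varepsilon)^{O(1)}$. Hence, for a suitable $h=(\varepsilon/\sigma)^{O(1)}$, the contributions sum to $(1\pm\varepsilon/4)z^p$. Rescaling gives (1). There are $O(W/h)$ coordinates, each contributing $O(h)z^p$, which gives (2). ∎

After dividing $\varepsilon$ by a constant, it suffices to approximate squared Euclidean distances between embedded strings. From now on, $P$ and $T$ are sequences $\mathbb Z\to\mathbb R^\Gamma$ that vanish outside $[0,m)$ and $[0,n)$ respectively. All norms are Euclidean, and intervals consist of integers.

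Let $(U^hx)(t)=x(t-h)$. Let $1_Ix$ be $x$ with its entries outside $I$ set to zero. For an alignment $i\ge0$ and a prefix length $a$, put
$$Z_a(i)=1_{[i,i+a)}(T-U^iP).$$
Our task is to estimate $\|Z_m(i)\|^2$. This number is either zero or between $1$ and $n^{O(1)}$.

An **atom of $x$** is a sequence $\pm U^h(1_Ix)$, where $I$ is an interval. We call $x$ its *base* and say that it *occupies* $I+h$. Its norm is at most $\|x\|$. An atom is stored symbolically, by its sign, shift, interval and the name of its base. Shifting an atom, or restricting it to an interval, gives another atom of the same base.

## 3. Difference covers of approximate periods

Put $L=2\lceil\log_2m\rceil+3$ and $M=2L^3$. If $q>L$, then $2^q>qm+1$. The pigeonhole principle therefore gives:

> **(P)** Any list of more than $L$ integers from $[0,m]$ has two different sets of indices with the same sum.

### 3.1 A cover with few generators

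**Lemma 4.** Every $S\subseteq[0,m]$ has a subset $G$ of at most $L$ positive integers such that every $s\in S$ is a combination of $G$ with coefficients in $\{-1,0,1\}$. The set $G$ can be found in $m^{O(1)}$ time.

*Proof.* Greedily choose a maximal $G\subseteq S$ whose subset sums are distinct. Then $0\notin G$, and $|G|\le L$ by (P). If $s\in S\setminus G$, two different subsets of $G\cup\{s\}$ have the same sum. Exactly one of them contains $s$, so we can solve for $s$. The running time is polynomial because $2^L=O(m^2)$. ∎

Thus every element of $S$ is a difference of two subset sums of $G$. The next lemma finds short representations quickly, without storing $S$.

We use two published facts about a lattice $\Lambda$ of rank $d$ and its dual $\Lambda^*=\{w\in\operatorname{span}\Lambda:\langle w,\Lambda\rangle\subseteq\mathbb Z\}$.

* If every nonzero vector of $\Lambda^*$ has length at least $\mu$, then $\Lambda$ has $d$ linearly independent vectors of length at most $d/\mu$ [Ban].
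* A shortest nonzero vector, and $d$ independent vectors of minimum maximum length, can be computed in time $2^{O(d)}$ times a polynomial in the input size [MV].

**Lemma 5 (decoder).** Let $g=(g_1,\dots,g_d)\in[1,m]^d$ with $d\le L$. In $m^{O(1)}$ time one can build a structure of size $L^{O(1)}$ with the following behaviour. Given $s\in[0,m]$, in $L^{O(1)}$ time it either fails or returns $x\in\mathbb Z^d$ with $\langle x,g\rangle=s$ and $\|x\|_1\le M$. It does not fail if a solution $x^*\in\{-1,0,1\}^d$ exists.

*Proof.* The case $d=0$ is trivial.

*Preprocessing.* Let $\Lambda_0=\{x\in\mathbb Z^d:\langle x,g\rangle=0\}$. While a shortest nonzero $w_j\in\Lambda_j^*$ exists and has length below $1/(2\sqrt d)$, put $\Lambda_{j+1}=\Lambda_j\cap w_j^\perp$. Since $w_j$ is primitive, there is $u_j\in\Lambda_j$ with $\langle u_j,w_j\rangle=1$. Store $w_j$ and $u_j$.

The rank drops at each step, so the process ends with some $\Lambda_J$, where $J<d$. By the facts above, we can find and store independent vectors $z_l\in\Lambda_J$ that span $\operatorname{span}\Lambda_J$ and have length at most $2d^{3/2}$.

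We have $\det\Lambda_0\le\|g\|$ and $\det\Lambda_{j+1}=\|w_j\|\det\Lambda_j$. So every $\Lambda_j$ is an integer lattice of determinant at most $m\sqrt d$, and its LLL-reduced bases have $L^{O(1)}$ bits. The same bound holds for $w_j$, for $z_l$, and for $u_j$ when it is computed by the extended Euclidean algorithm. Preprocessing takes $2^{O(L)}=m^{O(1)}$ time.

*Query.* Find any integer solution $x$ of $\langle x,g\rangle=s$ by the extended Euclidean algorithm, failing if there is none. Write $\lfloor\cdot\rceil$ for rounding to a nearest integer.

1. For $j=0,\dots,J-1$, replace $x$ by $x-\lfloor\langle x,w_j\rangle\rceil u_j$.
2. Write the orthogonal projection of $x$ onto $\operatorname{span}\Lambda_J$ as $\sum_l\alpha_lz_l$, and subtract $\sum_l\lfloor\alpha_l\rceil z_l$ from $x$.
3. Return $x$ if $\|x\|_1\le M$, and otherwise fail.

All steps preserve $\langle x,g\rangle=s$.

Suppose $x^*$ exists. We claim that $x-x^*\in\Lambda_j$ after $j$ iterations of step 1. This holds for $j=0$. If it holds for $j$, then $\langle x-x^*,w_j\rangle$ is an integer, while $|\langle x^*,w_j\rangle|<1/2$. Rounding therefore returns exactly that integer, and the update puts $x-x^*$ in $\Lambda_{j+1}$.

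Consequently, the component of the final $x$ orthogonal to $\operatorname{span}\Lambda_J$ has length at most $\|x^*\|\le\sqrt d$. By step 2, the other component has length at most $d^{5/2}$. Hence $\|x\|_1\le\sqrt d\,(\sqrt d+d^{5/2})\le M$. ∎

### 3.2 Composing shifts

For $0\le s\le a\le m$, define the self-difference
$$\Delta_{a,s}=1_{[s,a)}(P-U^sP).$$
A small value of $\|\Delta_{a,s}\|$ means that $s$ is an approximate period of the prefix of length $a$. This norm is nondecreasing in $a$.

**Lemma 6 (telescoping).** Let $h=\pm g_1\pm\dots\pm g_q$, where the $g_j\in[0,a/4]$ are integers, possibly repeated. Let $J$ be an interval such that $J$ and $J+h$ both lie in $[0,a)$. Then $1_J(U^{-h}P-P)$ is a sum of at most $2q$ atoms, at most two of $\Delta_{a,g_j}$ for each index $j$. They can be listed in $O(q+1)$ time without access to $P$.

In particular, if $0\le h\le a$, then
$$\|\Delta_{a,h}\|\le2\sum_j\|\Delta_{a,g_j}\|.\tag{1}$$

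*Proof.* Split $J$ into at most two intervals of at most $\lceil a/2\rceil$ points, and let $J'$ be one of them. A translate of $J'$ lies in $[0,a)$ exactly when its left endpoint lies in $[0,A]$, where $A=a-|J'|$. Note that $A\ge\lfloor a/2\rfloor\ge2g_j$ for every $j$.

We move $J'$ to $J'+h$ by the steps $\pm g_j$, in the following order. While steps of both signs remain, take a positive step if the left endpoint is at most $A/2$, and a negative step otherwise. Once only one sign remains, the endpoint moves monotonically to its final position, which lies in $[0,A]$. So every intermediate translate lies in $[0,a)$.

For $t\in J'$, a step from offset $u$ to $u+g$ contributes
$$P(t+u+g)-P(t+u)=\Delta_{a,g}(t+u+g).$$
Similarly, a step from $u$ to $u-g$ contributes $-\Delta_{a,g}(t+u)$. As a function of $t\in J'$, each contribution is an atom. The contributions sum to $P(t+h)-P(t)$.

For (1), take $J=[0,a-h)$. ∎

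### 3.3 Approximate periods break only a few times

An approximate period of one prefix can be far from a period of a longer prefix. A second use of (P) confines this to a few places.

**Lemma 7 (stages).** Given $\rho>0$, one can partition $[0,m)$ in polynomial time into $N=O(L^3)$ intervals, called *stages*, whose lengths are powers of two. Every stage $[a,b)$ of length greater than 1 satisfies $b-a\le a/2$ and
$$\|\Delta_{a,s}\|\le\rho\ \Longrightarrow\ \|\Delta_{b,s}\|\le2L\rho\qquad\text{for all }0\le s<(b-a)/2.\tag{2}$$

*Proof.* The first stage is $[0,1)$. For each power of two $A<m$, we partition $[A,A')$, where $A'=\min\{2A,m\}$.

Put $t_0=A$. Given $t_j$, let $t_{j+1}$ be the least integer in $(t_j,A']$ for which some $s_j\in[0,A/4]$ satisfies
$$\|\Delta_{t_j,s_j}\|\le\rho\quad\text{and}\quad\|\Delta_{t_{j+1},s_j}\|>2L\rho.$$
Stop if there is no such integer.

There are at most $L$ witnesses $s_j$. Otherwise, (P) gives a nontrivial relation among $s_0,\dots,s_L$ with coefficients in $\{-1,0,1\}$. Let $j$ be the least index with a nonzero coefficient. Then $s_j$ is a signed sum of at most $L$ witnesses $s_l$ with $l>j$. Each of them satisfies
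$$\|\Delta_{t_{j+1},s_l}\|\le\|\Delta_{t_l,s_l}\|\le\rho.$$
By (1), $\|\Delta_{t_{j+1},s_j}\|\le2L\rho$, a contradiction.

Cut $[A,A')$ at $t_j-1$ and at $t_j$ for every $j\ge1$. This gives $O(L)$ parts. By the minimality of each $t_{j+1}$ and the stopping rule, every part of length greater than 1 satisfies the implication in (2) for all $s\le A/4$. By monotonicity, so do its subintervals. Finally, split each part into $O(L)$ intervals whose lengths are powers of two not exceeding $\max\{1,A/2\}$. ∎

## 4. Fingerprints that support shifts and cuts

Let $\mathcal X$ be a fixed family of $n^{O(1)}$ sequences supported in $[0,m)$, whose nonzero entries are differences of two embedded letters. Let $\mathcal Y\subseteq\mathcal X$ have $\tilde O(1)$ members. Only $\mathcal Y$ is known during preprocessing.

**Lemma 8.** Let $n^{-O(1)}\le\delta\le1/2$. From $\mathcal Y$ one can sample a linear map $\mathrm{sk}$ on sequences supported in $[0,m)$, together with auxiliary data, with the following properties.

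1. The map, the auxiliary data and each sketch take $\tilde O(\delta^{-2})$ space. The sketch of a string placed on an interval of $[0,m)$ can be accumulated in $\tilde O(\delta^{-2})$ time per letter.
2. W.h.p., simultaneously for all $x\in\mathcal X$, $y\in\mathcal Y$, intervals $I$ and shifts $h$, one can compute from $\mathrm{sk}(x)$, in $\tilde O(\delta^{-2})$ time,
$$\langle1_Ix,U^hy\rangle\pm\delta\|x\|\|y\|\qquad\text{and}\qquad\|1_Ix\|^2\pm\delta\|x\|^2.$$

*Proof.* We may assume $I\subseteq[0,m)$, $|h|<m$ and $y\ne0$. Put $\omega=e^{\pi\mathrm i/m}$.

*Cuts.* For $t\in[0,m)$, Fourier inversion modulo $2m$ gives
$$1_I(t)=\sum_{-m<\eta\le m}f_I(\eta)\omega^{\eta t},\qquad f_I(\eta)=\frac1{2m}\sum_{t'\in I}\omega^{-\eta t'}.$$
Summing the geometric series shows that $|f_I(\eta)|\le\beta(\eta):=1/\max\{1,|\eta|\}$. It also lets us compute $f_I(\eta)$ in $\tilde O(1)$ time.

Let $H=\sum_\eta\beta(\eta)=O(\log m)$, and sample $\eta$ with probability $\beta(\eta)/H$. This distribution does not depend on $I$. At query time put $\gamma=Hf_I(\eta)/\beta(\eta)$. Then
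$$|\gamma|\le H,\qquad\mathbb E[\gamma\,\omega^{\eta t}]=1_I(t).\tag{3}$$

*Inner products.* Define the fingerprint $\hat x(\xi,c)=\sum_tx(t)_c\,\omega^{\xi t}$ for $\xi\in\mathbb Z_{2m}$ and a coordinate $c$. Independently of $\eta$, sample $(\xi,c)$ with probability $|\hat y(\xi,c)|^2/(2m\|y\|^2)$. These probabilities sum to 1 by Parseval's identity.

Store $\eta,\xi,c$ and $\|y\|^2/\hat y(\xi,c)$. The sketch of $x$ contains $\hat x(\xi+\eta,c)$. The estimator is
$$E_1=\gamma\,\omega^{-\xi h}\,\|y\|^2\,\frac{\hat x(\xi+\eta,c)}{\hat y(\xi,c)}.$$
For $t,t'\in[0,m)$, the number $t-t'-h$ is divisible by $2m$ only if it is zero. Therefore
$$\mathbb E[E_1\mid\eta]=\frac\gamma{2m}\sum_{\xi,c}\omega^{-\xi h}\,\hat x(\xi+\eta,c)\,\overline{\hat y(\xi,c)}=\gamma\sum_t\omega^{\eta t}\langle x(t),y(t-h)\rangle.$$
By (3), $\mathbb EE_1=\langle1_Ix,U^hy\rangle$. By Parseval's identity, $\mathbb E|E_1|^2\le H^2\|x\|^2\|y\|^2$.

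*Norms.* Sample $\eta$ as above. Independently, choose a uniform coordinate $c$ and four-wise independent signs $\zeta_t$, as in [AMS]. The sketch contains
$$A=\sum_t\zeta_tx(t)_c\qquad\text{and}\qquad A'=\sum_t\zeta_t\omega^{\eta t}x(t)_c.$$
Put $E_2=\gamma\Gamma AA'$. Averaging over the signs, then $c$, then $\eta$ gives $\mathbb EE_2=\|1_Ix\|^2$.

When $|AA'|^2$ is averaged over the signs, only the three pairings of the four indices survive. Each contributes at most $(\sum_tx(t)_c^2)^2$ in absolute value. By Lemma 3(2), $\mathbb E|E_2|^2\le3H^2\kappa^2\|x\|^4$.

*Amplification.* For each $y$, and once more for norms, take the median of $O(\log n)$ means of $O(H^2\kappa^2\delta^{-2})$ independent real parts. Chebyshev's and Chernoff's inequalities give any desired inverse-polynomial failure probability per query. There are only $n^{O(1)}$ possible queries, so a union bound finishes the proof. ∎

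The guarantee covers all queries at once, so we may choose queries adaptively.

**Corollary 9.** Suppose $V$ is given as a sum of at most $B$ atoms whose bases belong to $\mathcal X$ and have norm at most $2R$. Suppose also that the atoms with bases outside $\mathcal Y$ occupy pairwise disjoint intervals. On the event of Lemma 8(2), the sketches of the bases give $\|V\|^2\pm4B^2\delta R^2$ in $\tilde O(B^2\delta^{-2})$ time.

*Proof.* Expand $\|V\|^2$ into at most $B^2$ inner products. If one of the two bases is $y\in\mathcal Y$, use
$$\langle U^h1_Ix,\ U^{h'}1_{I'}y\rangle=\langle1_{I\cap(I'+h'-h)}\,x,\ U^{h'-h}y\rangle.$$
Otherwise, the inner product is either zero by disjointness or has the form $\|1_Ix\|^2$. Each estimate has error at most $4\delta R^2$. ∎

**Precision.** A nonzero $y\in\mathcal Y$ has norm at least 1. So a sampled denominator $\hat y(\xi,c)$ has modulus below $n^{-C}$ with probability at most $\Gamma n^{-2C}$. For a large constant $C$, this happens for no sample w.h.p.

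Every estimator is then a product of constantly many polynomially bounded factors. Each factor is either directly computable or a sum of at most $2m$ polynomially bounded terms. Fixed-point arithmetic with $O(\log n)$ bits therefore achieves any inverse-polynomial absolute error. It also realises the sampling distributions within any inverse-polynomial total variation distance. Below we have $R\ge1$, so halving $\delta$ absorbs these errors, and we ignore them from now on.

## 5. The streaming algorithm

We first handle one distance scale. "Time $t$" means that $T[0..t)$ has been read.

**Proposition 10.** Let $1\le r\le n^{O(1)}$. With $\tilde O(\varepsilon^{-2})$ space and worst-case time per letter, one can accept or reject each alignment $i$ at time $i+m$ so that w.h.p.:

* every $i$ with $\|Z_m(i)\|\le r$ is accepted;
* for every accepted $i$, the algorithm outputs $\|Z_m(i)\|^2\pm\varepsilon r^2/4$.

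### 5.1 Preprocessing

Apply Lemma 7 with $\rho=3r$. For a stage $[a,b)$ of length $2^q$, define
$$w_u=\max\{1,2^{u-1}\},\qquad J_u=[b-2^u,b)\qquad(0\le u\le q).$$
Apply Lemma 4 to
$$S=\{s\in[0,w_q):\|\Delta_{a,s}\|\le3r\},$$
and build the decoder of Lemma 5 for the resulting set $G$. If the stage has length 1, then $S=\{0\}$ and $G$ is empty. In all cases, Lemma 7 gives
$$g\le a/4\quad\text{and}\quad\|\Delta_{b,g}\|\le6Lr\qquad\text{for all }g\in G.\tag{4}$$

Let $\mathcal Y$ consist of these sequences $\Delta_{b,g}$, over all stages. We call them *pattern bases*. Let $\mathcal X$ also contain all *residuals*
$$e_{x,u}=1_{J_u}(U^{-x}T-P),$$
for all stages, levels $u$, and alignments $0\le x\le n-b$. Neither family depends on any random choice.

Set
$$R=(1+24LM)r,\qquad B=N(L+1)(4M+1),\qquad\delta=\frac{\varepsilon r^2}{16B^2R^2}.$$
Then $\delta^{-1}=\varepsilon^{-1}L^{O(1)}$. Sample $\mathrm{sk}$ by Lemma 8. Store the stages, the decoders, the sketches of all pattern bases, and all sketches $\mathrm{sk}(1_{J_u}P)$. Discard $P$.

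### 5.2 The invariant

A **certificate for $(i,a)$** is a list of atoms whose sum is exactly $Z_a(i)$, together with the sketches of their bases. Each base must be a pattern base or a residual, and must have norm at most $2R$. The residual atoms must occupy pairwise disjoint subintervals of $[i,i+a)$.

Let $a$ be the total length of the first $j$ stages. At time $i+a$, the algorithm accepts or rejects $i$ *at length $a$*. We maintain two properties.

* **(I1)** If $\|Z_a(i)\|\le r$, then $i$ is accepted.
* **(I2)** If $i$ is accepted, then $\|Z_a(i)\|\le2r$, and the algorithm produces a certificate for $(i,a)$ with at most $j(L+1)(4M+1)$ atoms.

At length 0, every alignment is accepted with the empty certificate.

### 5.3 One stage

Fix a stage $[a,b)$ of length $2^q$. A *$u$-block* is an interval $[jw_u,(j+1)w_u)$ of alignments. These blocks are nested across levels, and 0-blocks are singletons.

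The **leader** $\lambda$ of a $q$-block is its first alignment accepted at length $a$, if there is one. An alignment $i\ge\lambda$ in that block is a **follower** if the decoder succeeds on $i-\lambda$. The leader is itself a follower. Whether $i$ is a follower is known at time $i+a$, and can be recomputed later from $\lambda$. Since $w_q-1\le a$, every follower satisfies $i\le\lambda+a$.

**Claim.** Let $x\le i$ be followers in the same $q$-block, and let $I\subseteq[i,x+b)$ be an interval. Then $1_I(U^xP-U^iP)$ is a sum of at most $4M$ atoms of pattern bases, and these can be listed in $\tilde O(1)$ time. In particular, its norm is at most $24LMr$.

*Proof.* The decoder writes $i-x=(i-\lambda)-(x-\lambda)$ as a signed sum of at most $2M$ generators. Both $I-i$ and $I-x$ lie in $[0,b)$. Apply Lemma 6 with prefix length $b$, $J=I-i$ and $h=i-x$, and shift the result by $i$. The norm bound follows from (4). ∎

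The stage performs two operations for each alignment $i$.

**Entry, at time $i+a$.** If $i$ is a leader, save $i$ and its certificate at length $a$.

For every level $u$ at which $i$ is the first follower of its $u$-block, schedule a *probe*. The probe sketches the text positions $J_u+i$ as they arrive and subtracts the stored $\mathrm{sk}(1_{J_u}P)$. It thus obtains $\mathrm{sk}(e_{i,u})$ at time $i+b$. None of these positions has been read at entry, because $J_u\subseteq[a,b)$.

**Exit, at time $i+b$.** Reject $i$ if it is not a follower. Otherwise, let $i_u$ be the first follower in the $u$-block of $i$, so that
$$\lambda=i_q\le i_{q-1}\le\dots\le i_0=i.$$
The probes for all $e_{i_u,u}$ have finished. Reject $i$ if the estimate of some $\|e_{i_u,u}\|^2$ exceeds $2R^2$.

Otherwise, define
$$I_*=[i,\lambda+a),\qquad I_q=[\lambda+a,\lambda+b),\qquad I_u=[i_{u+1}+b,\ i_u+b)\quad(0\le u<q).$$
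These intervals, some possibly empty, partition $[i,i+b)$. For $u<q$ we have $i_u-i_{u+1}<w_{u+1}=2^u$. For all $u$ we have $i_u+b-2^u\ge\lambda+a\ge i$. Hence
$$I_u\subseteq J_u+i_u\subseteq[i,\ i_u+b)\qquad(0\le u\le q).\tag{5}$$

Adding and subtracting a shifted copy of $P$ on each interval gives the exact identity
$$
\begin{aligned}
Z_b(i)={}&1_{I_*}Z_a(\lambda)+1_{I_*}(U^\lambda P-U^iP)\\
&+\sum_{u=0}^q\Big(1_{I_u}U^{i_u}e_{i_u,u}+1_{I_u}(U^{i_u}P-U^iP)\Big).
\end{aligned}\tag{6}
$$

Convert (6) into a list of atoms as follows.

* For the first term, restrict the atoms of the leader's certificate to $I_*$.
* Each residual term is already one atom.
* Expand each of the remaining $q+2$ terms by the Claim.

Estimate the squared norm of the sum by Corollary 9. Accept $i$ at length $b$ if and only if the estimate is at most $2r^2$. If $i$ is accepted, pass the list and the sketches of its bases to the next stage as its certificate. The last stage outputs the estimate.

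When a letter arrives, we first feed it to all running probes. We then process the stages from left to right, so that each exit precedes the corresponding entry into the next stage.

### 5.4 Correctness

Condition on the event of Lemma 8(2), and assume (I1) and (I2) at length $a$. We prove them at length $b$.

*Proof of (I2).* Suppose a follower $i$ passes the residual tests. Since $\delta\le1/2$, each tested residual has norm at most $2R$. The pattern bases have norm at most $6Lr\le2R$.

The inherited residual atoms occupy disjoint subintervals of $I_*$, and the new ones occupy the disjoint intervals $I_u$. As $q+2\le L+1$, at most $(L+1)(4M+1)$ atoms have been added. So (6) gives a certificate of the required size.

By Corollary 9, the estimate has error at most
$$4B^2\delta R^2=\varepsilon r^2/4.\tag{7}$$
Acceptance therefore implies $\|Z_b(i)\|^2\le2r^2+\varepsilon r^2/4\le4r^2$.

*Proof of (I1).* Suppose $\|Z_b(i)\|\le r$. Then $\|Z_a(i)\|\le r$, so $i$ was accepted at length $a$. Its block therefore has a leader $\lambda\le i$, and $\|Z_a(\lambda)\|\le2r$.

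On $[i,\lambda+a)$ we have $U^\lambda P-U^iP=Z_a(i)-Z_a(\lambda)$. Hence $\|\Delta_{a,i-\lambda}\|\le3r$, that is, $i-\lambda\in S$. By Lemmas 4 and 5, $i$ is a follower.

By (5),
$$U^{i_u}e_{i_u,u}=1_{J_u+i_u}Z_b(i)-1_{J_u+i_u}(U^{i_u}P-U^iP).$$
The Claim gives $\|e_{i_u,u}\|\le r+24LMr=R$, so all residual tests pass. By (7), the final estimate is at most $r^2+\varepsilon r^2/4\le2r^2$. Thus $i$ is accepted.

By induction, the invariant holds at length $m$, and (7) bounds the output error. Estimation errors do not accumulate across stages, because certificates are exact identities.

### 5.5 Space and time

Fix a stage. The leader's record for the $j$-th $q$-block is needed only between times $jw_q+a$ and $(j+1)w_q+b$. This span has length $w_q+2^q\le3w_q$, so $O(1)$ records are needed at any time.

The probe of the $j$-th $u$-block must hold a sketch only between times $jw_u+b-2^u$ and $(j+1)w_u+b$. This span has length at most $3w_u$, so $O(1)$ probe sketches per level are needed at any time.

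Probes that have not started need no storage. At time $t$, for each level $u$, we test whether $x=t-b+2^u$ is a follower, using its leader's record and the decoder. This is possible because $x+a\le t<x+b$. We start its probe if it is a follower and its $u$-block has no probe yet. Each probe records its alignment, which supplies the values $i_u$ at exit.

A certificate holds its own copies of at most $B$ sketches, so expired records and probes can be deleted. Altogether we keep $O(N(B+L))=\tilde O(1)$ sketches, each of size $\tilde O(\varepsilon^{-2})$.

Per letter, each stage updates $O(L)$ probes, makes $O(L)$ decoder calls, and builds and evaluates at most one certificate. This takes $\tilde O(\varepsilon^{-2})$ worst-case time in total. Proposition 10 follows. ∎

### 5.6 Proof of Theorem 1

Run Proposition 10 in parallel for $r^2=k=1,2,4,\dots$, up to the first value exceeding the largest possible distance. There are $O(\log n)$ scales.

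For an alignment $i$, put $D=\|Z_m(i)\|^2$ and take the smallest scale $k$ that accepts $i$.

* If $k>1$, then scale $k/2$ rejected $i$, so $D>k/2$. We output the estimate, whose error is at most $\varepsilon k/4\le\varepsilon D$.
* If $k=1$, the error is at most $\varepsilon/4$, and either $D=0$ or $D\ge1$. We output 0 if the estimate is below $1/2$, and the estimate otherwise.

Since $\varepsilon\ge m^{-1/2}$, every preprocessing step takes time polynomial in $m$, $\sigma$ and $\log n$. ∎

## 6. Circular sketches

We now prove Theorem 2. In this section $n=m$, sequences are indexed by $\mathbb Z_m$, and $U$ is the cyclic shift. We use the embedding for $p=0$, so squared distances equal Hamming distances. We may assume $\varepsilon\ge m^{-1/2}$, since otherwise the sketch can be the whole string.

The two encoders cannot communicate. They must therefore agree on an approximate alignment, and neither can use frequencies chosen by the other. The next two lemmas deal with these issues. The first combines coordinate sampling with min-wise hashing [Bro].

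**Lemma 11.** For $k\ge1$, shared randomness can be used to select a rotation $X'$ of each string $X$ with the following property. If some rotation of $X$ is within Hamming distance $k$ of $Y$, then $\mathrm{dist}_0(X',Y')\le40k\ln m$ with probability at least $1/2$.

*Proof.* Include each position in a shared set $A$ independently with probability $1/(10k)$. Define the $m$-element set
$$\mathcal M_X=\{(z,j):1\le j\le\#\{t:(U^tX)|_A=z\}\}.$$
Take its least element $(z,j)$ in a shared random order. Let $X'$ be a rotation of $X$ with $X'|_A=z$.

Suppose $\mathrm{dist}_0(U^sX,Y)\le k$. For each $t$, the strings $U^{t+s}X$ and $U^tY$ differ on $A$ with probability at most $1/10$. Thus $\mathbb E|\mathcal M_X\triangle\mathcal M_Y|\le m/5$, and the two least elements differ with probability at most $1/5$.

The probability that some rotation of $X$ and some rotation of $Y$ agree on $A$ while having distance above $40k\ln m$ is at most $m^2\cdot m^{-4}\le1/4$. Outside these two events, the conclusion holds. ∎

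**Lemma 12.** With shared randomness, there are a linear sketch $\mathrm{lin}$ and a sketch $\mathrm{samp}$, each of size $\tilde O(\delta^{-2})$ w.h.p., such that $\mathrm{lin}(x)$ and $\mathrm{samp}(v)$ give $\langle x,U^hv\rangle\pm\delta\|x\|\|v\|$ for all $h$, w.h.p.

*Proof.* Assume $v\ne0$. Let $a,b\in\mathbb C^Q$, with $Q=m\Gamma$, be the unitary Fourier transforms of $x$ and $v$ along $\mathbb Z_m$. Then
$$\langle x,U^hv\rangle=\sum_ja_j\overline{b_j}z_j,$$
where $z_j$ is a complex number of modulus 1 determined by $j$ and $h$.

For $0\le\ell\le\lceil\log_2Q\rceil$, let $\chi_{\ell,j}\in\{-1,0,1\}$ be shared, independent, symmetric variables that are nonzero with probability $2^{-\ell}$. The linear sketch stores $A_\ell=\sum_j\chi_{\ell,j}a_j$ for every $\ell$.

Put
$$\ell(j)=\min\big\{\lceil\log_2Q\rceil,\ \lfloor\log_2(\|v\|^2/|b_j|^2)\rfloor\big\},$$
where the second term is infinite if $b_j=0$. The sketch $\mathrm{samp}(v)$ stores $(j,\ell(j),b_j)$ whenever $\chi_{\ell(j),j}\ne0$. The expected number of stored triples is
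$$\sum_j2^{-\ell(j)}\le\sum_j\left(\frac1Q+\frac{2|b_j|^2}{\|v\|^2}\right)=3.$$

The estimator is
$$\sum_j2^{\ell(j)}\chi_{\ell(j),j}\,A_{\ell(j)}\,\overline{b_j}z_j.$$
Expand $A_{\ell(j)}$ as a sum over $j'$.

* The terms with $j'=j$ are independent. Their sum has the required mean, and its variance is at most $\sum_j2^{\ell(j)}|a_j|^2|b_j|^2\le\|x\|^2\|v\|^2$.
* The other terms involve the variables $2^\ell\chi_{\ell,j}\chi_{\ell,j'}$, indexed by $\ell$ and unordered pairs $\{j,j'\}$. These have mean zero and are orthonormal, and each occurs at most twice. So the sum of these terms has second moment at most $2\|x\|^2\|v\|^2$.

The variance is therefore $O(\|x\|^2\|v\|^2)$. A median of means over $O(\delta^{-2}\log m)$ independent real parts gives the required accuracy. Chernoff's inequality bounds the total number of triples. For the polynomially bounded sequences used below, $O(\log m)$ bits per stored number suffice. ∎

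*Proof of Theorem 2.* For each power of two $k<2m$, perform $O(\log m)$ independent trials. Put $K=k+40k\ln m$ and
$$\delta=\frac{\varepsilon k}{16(L+1)^2K}=\frac{\varepsilon}{O(L^3)}.$$

*Encoding.* In each trial, select $X'=U^\alpha X$ by Lemma 11. Apply Lemma 4 to
$$S=\{s\in[0,m):\|X'-U^sX'\|^2\le K\},$$
obtaining $G$, and put $v_g=X'-U^gX'$ for $g\in G$. Using fresh shared randomness for the sketches, store:

* $\alpha$ and $G$;
* $\mathrm{lin}(X')$, and $\mathrm{lin}(v_g)$ and $\mathrm{samp}(v_g)$ for every $g\in G$;
* the linear sketch of $X'$ from [AMS], which has size $\tilde O(\delta^{-2})$ and estimates squared norms within a factor $1\pm\delta$ w.h.p.

The total size is $\tilde O(\varepsilon^{-2})$. The string $Y$ is encoded in the same way, with $Y'=U^\beta Y$.

*Decoding.* For a shift $s$, put $s'=(s+\beta-\alpha)\bmod m$ and $e=Y'-X'$. The required distance is
$$D=\|Y-U^sX\|^2=\|e+(X'-U^{s'}X')\|^2.$$
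Both linear sketches of $e$ are available by subtraction. Call a trial *usable for $s$* if the estimate of $\|e\|^2$ is at most $2K$ and $s'$ is a $\{-1,0,1\}$-combination of the generators $G$ stored for $X$.

In a usable trial, telescoping writes $X'-U^{s'}X'$ as a sum of at most $L$ terms $\pm U^hv_g$. These terms and $e$ all have squared norm at most $4K$. Lemma 12 and the estimate of $\|e\|^2$ give all their pairwise inner products. We therefore obtain $D$ with error at most $4(L+1)^2\delta K=\varepsilon k/4$.

If $D\le k$, then w.h.p. some trial at scale $k$ has $\|e\|^2\le40k\ln m$. In that trial, the triangle inequality for Hamming distance gives $s'\in S$, so the trial is usable.

Take the smallest $k$ with a usable trial and conclude as in Section 5.6. A union bound covers all $m$ shifts. ∎

## References

* [AMS] N. Alon, Y. Matias, M. Szegedy. The space complexity of approximating the frequency moments. *J. Comput. Syst. Sci.* 58, 1999.
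* [Ban] W. Banaszczyk. New bounds in some transference theorems in the geometry of numbers. *Math. Ann.* 296, 1993.
* [BGSV] P. Bille, I. L. Gørtz, B. Sach, H. W. Vildhøj. Time-space trade-offs for longest common extensions. arXiv:1211.0270, 2012.
* [Bro] A. Z. Broder. On the resemblance and containment of documents. *Compression and Complexity of Sequences*, 1997.
* [CFPSS] R. Clifford, A. Fontaine, E. Porat, B. Sach, T. Starikovskaya. The k-mismatch problem revisited. *SODA* 2016.
* [CGKKP] T. M. Chan, S. Golan, T. Kociumaka, T. Kopelowitz, E. Porat. Approximating text-to-pattern Hamming distances. *STOC* 2020. arXiv:2001.00211.
* [CM] M. S. Crouch, A. McGregor. Periodicity and cyclic shifts via linear sketches. *APPROX* 2011.
* [CS] R. Clifford, T. Starikovskaya. Approximate Hamming distance in a stream. *ICALP* 2016. arXiv:1602.07241.
* [GKKPU] S. Golan, T. Kociumaka, T. Kopelowitz, E. Porat, P. Uznański. Improved circular k-mismatch sketches. *APPROX* 2020. arXiv:2006.13673.
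* [KR] R. M. Karp, M. O. Rabin. Efficient randomized pattern-matching algorithms. *IBM J. Res. Dev.* 31, 1987.
* [LLS] J. C. Lagarias, H. W. Lenstra, C. P. Schnorr. Korkin–Zolotarev bases and successive minima of a lattice and its reciprocal lattice. *Combinatorica* 10, 1990.
* [MV] D. Micciancio, P. Voulgaris. A deterministic single exponential time algorithm for most lattice problems based on Voronoi cell computations. *SIAM J. Comput.* 42, 2013.
* [PP] B. Porat, E. Porat. Exact and approximate pattern matching in the streaming model. *FOCS* 2009.
* [Sch] I. J. Schoenberg. Metric spaces and positive definite functions. *Trans. Amer. Math. Soc.* 44, 1938.
* [SSU] T. Starikovskaya, M. Svagerka, P. Uznański. $L_p$ pattern matching in a stream. *APPROX* 2020. arXiv:1907.04405.
* [TV] T. Tao, V. Vu. *Additive Combinatorics*. Cambridge University Press, 2006.
* [Uzn] P. Uznański. Small-space streaming Hamming approximation. arXiv:2611.24768, 2026.
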